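# The strong Macdonald norm theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** The strong Macdonald theorem of Fishel, Grojnowski and Teleman says that the cohomology of the Lie superalgebra $\mathfrak g[z,\xi]$ is a free algebra. Its Euler characteristic is Macdonald's constant term identity, that is, the norm of the polynomial $1$. We prove the corresponding theorem for every symmetric and nonsymmetric Macdonald polynomial. The Ext algebra categorifying the norm is free, and the degrees of its generators are given by exponents of ideal hyperplane arrangements. The case of the polynomial $1$ gives a new proof of the strong Macdonald theorem. We also prove the conjectures of Kato, Khoroshkin and Makedonskyi on the existence and orthogonality of Macdonald complexes, for all simple $\mathfrak g$.

## 1. Introduction

### 1.1. The problem

Let $\mathfrak g\supset\mathfrak b\supset\mathfrak h$ be a simple complex Lie algebra of rank $r$ with Borel and Cartan subalgebras. Write $\Phi\supset\Phi^+$ for the roots, $P\supset Q$ for the weight and root lattices, and $W$ for the Weyl group. Let $\mathfrak I=\mathfrak b+z\mathfrak g[z]$, and let $\xi$ be an odd variable.

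Let $\mathcal D$ and $\mathcal D^{\mathfrak g}$ be the bounded derived categories of finite-dimensional modules over $\mathfrak I[\xi]$ and $\mathfrak g[z,\xi]$, graded by $\mathfrak h$-weight, $z$-degree and $\xi$-degree. Up to shifts, the simple modules are the characters $\mathbb C_\lambda$ ($\lambda\in P$) and the irreducible $\mathfrak g$-modules $L(\lambda)$, respectively. Let $\mathbf q$ raise the $z$-degree by one. Let $\mathbf t$ raise the $\xi$-degree by one and apply $[1]$. These functors multiply supercharacters by $q$ and $t$.

For $B\subset P$, let $\mathcal D_B$ consist of the complexes whose cohomology has weights in $B$. Put
$$H_B(M,N)=\bigoplus_{i,k,m}\operatorname{Hom}_{\mathcal D/\mathcal D_B}(M,\mathbf q^k\mathbf t^mN[i]).$$
The displayed summand has *degree* $(i,k,m)$. We use superscripts for $i$ and subscripts for the *$q$-degree* $k$.

The Euler characteristic of $H_\emptyset$ is $\kappa=(q;q)_\infty^r/(t;q)_\infty^r$ times Cherednik's pairing. In $\mathcal D^{\mathfrak g}$ one obtains Macdonald's pairing in the same way [Kh, KKM].

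Write $\mu_+$ for the dominant element of $W\mu$. Put $\mu\prec\lambda$ if $\mu_+<\lambda_+$, or if $\mu_+=\lambda_+$ and $\mu>\lambda$, where $<$ is the dominance order. The Macdonald polynomials $E_\lambda$ and $P_\lambda$ are obtained by Gram–Schmidt orthogonalization along $\prec$ and $<$. The categorical form of orthogonalization is the Verdier quotient, so we define
$$A_\lambda=H_{\prec\lambda}(\mathbb C_\lambda,\mathbb C_\lambda).$$
For dominant $\lambda$, let $A^{\mathfrak g}_\lambda$ be the analogous algebra for $L(\lambda)$ in the quotient of $\mathcal D^{\mathfrak g}$ by all shifts of the $L(\mu)$ with $\mu<\lambda$. These are the Ext algebras of the orthogonal projections of the simple modules. Their Euler characteristics are $\kappa\langle E_\lambda,E_\lambda\rangle$ and $\kappa\langle P_\lambda,P_\lambda\rangle$.

### 1.2. Previous results

* The Euler characteristics are given by Macdonald's norm formula and its nonsymmetric version, proved by Cherednik [C1, C2]; see also [M].
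* For $\lambda=0$ the algebras are $H^*(\mathfrak I[\xi],\mathfrak h)$ and $H^*(\mathfrak g[z,\xi],\mathfrak g)$. Fishel, Grojnowski and Teleman [FGT] computed them using a Laplacian, thereby proving the strong Macdonald conjecture of Hanlon and Feigin. Slofstra [S] extended this to parahoric and twisted algebras, again with trivial coefficients.
* The theory without $\xi$, corresponding to $t=0$, is governed by Weyl modules [CI, FKMO]. With $\xi$ present, Khoroshkin [Kh] constructed complexes categorifying $P_\lambda$ by abstract orthogonalization, but left their description open.
* Kato, Khoroshkin and Makedonskyi [KKM] categorified Cherednik's operators by functors $\mathbf Y^\omega$ and constructed infinite-dimensional eigenobjects for dominant $\lambda$. They conjectured (§0.2 there) that eigenobjects exist for all $\lambda$, and that they and their symmetrizations are Ext-orthogonal. They verified this for $\mathfrak{sl}_2$.

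### 1.3. New results

Given a positive system of roots, let $\operatorname{ht}\alpha$ denote the height of the **coroot** $\alpha^\vee$. Call a set $I$ of positive roots an *ideal* if $I^\vee$ is a lower set in the poset of positive coroots. Its *exponents* $\exp I$ form a multiset of $r$ nonnegative integers. For each $h\ge1$, the number of exponents that are at least $h$ equals the number of roots of height $h$ in $I$.

For $k\ge1$ put
$$I_k(\lambda)=\{\alpha>0:0<\langle\lambda,\alpha^\vee\rangle\le k\}\cup\{\alpha<0:0\le\langle\lambda,\alpha^\vee\rangle<k\}.$$
This is an ideal in the positive system $\bigcup_kI_k(\lambda)$. For dominant $\lambda$ put
$$J_k(\lambda)=\{\alpha>0:\langle\lambda,\alpha^\vee\rangle<k\},$$
an ideal in $\Phi^+$. A *free* algebra means a polynomial algebra on generators with $i=0$, tensored with an exterior algebra on generators with $i=1$.

**Theorem A.** *For every $\lambda\in P$ the algebra $A_\lambda$ is free. It has $r$ generators of degree $(0,0,1)$ and, for each $k\ge1$ and $m\in\exp I_k(\lambda)$, generators of degrees $(0,k,m+1)$ and $(1,k,m)$.*

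**Theorem B.** *For every dominant $\lambda$ the algebra $A^{\mathfrak g}_\lambda$ is free. Its generators have degrees $(0,k-1,m+1)$ and $(1,k,m)$, for $k\ge1$ and $m\in\exp J_k(\lambda)$.*

The Euler characteristic of Theorem B is Macdonald's norm formula:
$$\langle P_\lambda,P_\lambda\rangle=\prod_{\alpha>0}\ \prod_{k>\langle\lambda,\alpha^\vee\rangle}\frac{(1-q^kt^{\operatorname{ht}\alpha})(1-q^{k-1}t^{\operatorname{ht}\alpha})}{(1-q^kt^{\operatorname{ht}\alpha-1})(1-q^{k-1}t^{\operatorname{ht}\alpha+1})}.$$
The case $\lambda=0$ is the theorem of [FGT]. Our proof uses neither of these results.

**Theorem C.** *Let $n_\lambda\ge0$ be minimal such that $|I_k(\lambda)|=|\Phi^+|$ for all $k>n_\lambda$. For every $\lambda\in P$ there is a finite-dimensional complex $\mathbb M_\lambda\in\mathcal D_{\preceq\lambda}$ with the following properties.*

1. *Its supercharacter is $\displaystyle E_\lambda\cdot\prod_{k=1}^{n_\lambda}\prod_{m\in\exp I_k(\lambda)}(1-q^kt^{m+1})$.*
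2. *For each dominant coweight $\omega$ we have $\mathbf Y^\omega\mathbb M_\lambda\cong\mathbf q^{-\langle\lambda,\omega\rangle}\mathbf t^{a}\mathbb M_\lambda$, where $a=\sum_{\alpha>0,\ \langle\lambda,\alpha^\vee\rangle\le0}\langle\alpha,\omega\rangle$.*
3. *$H_\emptyset(\mathbb M_\lambda,\mathbb M_\mu)=0$ for $\lambda\ne\mu$.*
4. *For dominant $\lambda$, the derived induction of $\mathbb M_\lambda$ to $\mathfrak g[z,\xi]$ has character a nonzero multiple of $P_\lambda$. All graded Ext groups between these complexes vanish for distinct dominant weights.*

This proves both conjectures of [KKM, §0.2], including type $G_2$. As in the $\mathfrak{sl}_2$ case treated there, the complexes categorify integral forms of the polynomials, which the conjectures allow.

### 1.4. Method

We replace $\{\mu\prec\lambda\}$ by a Euclidean ball with $\lambda$ on its boundary, and inflate the ball to a half-space. In the limit the algebra becomes the cohomology of the abelian superalgebra $\mathfrak h[z,\xi]$. The algebra changes only when a point $\lambda-k\alpha$, with $\alpha$ a root, enters the ball. At that moment exactly two generators get divided by the linear form $\alpha$.

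This is a categorical counterpart of the intertwiner method [C3]. We use the reflection functors of [KKM], which are analogues of those of [BR], but we do not need their braid relations.

## 2. Quotient categories and symbols

For the purpose of signs we give $\xi$ cohomological degree $1$. Then $\mathbf t$ is a shift of an internal grading, and all signs are governed by $i$. We allow $z$-degrees in $|P/Q|^{-1}\mathbb Z$ and write $\mathbb C_{\lambda+k\delta}=\mathbf q^k\mathbb C_\lambda$. All functors below have DG enhancements and commute with $\mathbf q$ and $\mathbf t$. "Modulo $B$" means "in $\mathcal D/\mathcal D_B$".

Let $R=\Lambda(\mathfrak I/\mathfrak h)^*\otimes\operatorname{Sym}\mathfrak I^*$ be the relative cochain algebra of $(\mathfrak I[\xi],\mathfrak h)$, formed with restricted duals. Its weight space $R(\lambda-\mu)$ computes $H_\emptyset(\mathbb C_\lambda,\mathbb C_\mu)$. The central subalgebra $S=\operatorname{Sym}\mathfrak h^*\subset R$, with $\mathfrak h^*$ in degree $(0,0,1)$, acts on $\mathcal D$ and on all its quotients.

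By Drinfeld's description of DG quotients [D], the space $H_B(\mathbb C_\lambda,\mathbb C_\mu)$ is computed by the bar complex
$$\bigoplus_{n\ge0}\ \bigoplus_{\nu_1,\dots,\nu_n\in B}R(\nu_n-\mu)\otimes R(\nu_{n-1}-\nu_n)\otimes\dots\otimes R(\lambda-\nu_1)[n],\tag{2.1}$$
whose $n=0$ term is $R(\lambda-\mu)$.

**Lemma 1.** *Let $\lambda,\mu\notin B$.*

(a) *$H_B(\mathbb C_\lambda,\mathbb C_\mu)$ lies in degrees $k,m\ge0$ and is finite-dimensional for each $(k,m)$. Hence every $H_B(M,N)$ is bounded below in $q$-degree.*

(b) *$H_B(\mathbb C_\lambda,\mathbb C_\lambda)_0=S$.*

(c) *Suppose that $H_B(M,\mathbb C_\mu)$ and $H_B(\mathbb C_\mu,N)$ vanish in $q$-degrees $<a$ and $<b$, respectively. Then $H_B(M,N)\to H_{B\cup\{\mu\}}(M,N)$ is bijective in $q$-degrees $<a+b$.*

*Proof.* Pass to the normalized bar complex, in which all factors of the terms with $n\ge1$ lie in the augmentation ideal of $R$. Only finitely many tensors of monomials have a given weight and given $(k,m)$. This proves (a).

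The generators of $R$ of $q$-degree $0$ have weights in $-\Phi^+\cup\{0\}$. So no term with $n\ge1$ contributes to (b).

For (c), apply [D] to the quotient by $\mathbb C_\mu$ and its shifts. The fibre of the map is the derived tensor product of the two Hom complexes over the endomorphism complex of $\mathbb C_\mu$. By (a), the latter lies in nonnegative $q$-degrees. ∎

If $\lambda\notin B$, taking $\lambda$-weight spaces gives an algebra homomorphism
$$\operatorname{res}:H_B(\mathbb C_\lambda,\mathbb C_\lambda)\to A_\infty:=H^*(\mathfrak h[z,\xi],\mathfrak h).$$
The algebra $A_\infty$ is free over $S$ on copies of $\mathfrak h^*$ in degrees $(0,k,1)$ and $(1,k,0)$, for $k\ge1$.

Consider a class with $i\in\{0,1\}$ and $q$-degree $k\ge1$. Its *symbol* in $S\otimes\mathfrak h^*$ is its restriction modulo products of two elements of positive $q$-degree. A homogeneous class with a nonzero symbol of polynomial degree $m$ has degree $(i,k,m+1-i)$.

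For $I\subset\Phi$ let
$$D(I)=\{\sigma\in S\otimes\mathfrak h^*:\sigma(\alpha^\vee)\in\alpha S\text{ for all }\alpha\in I\}.$$
This is the module of logarithmic vector fields of the arrangement $\{\ker\alpha\}_{\alpha\in I}$. We use the following theorem, applied to the dual root system.

**Theorem** [ABCHT, Theorem 1.1]. *If $I$ is an ideal, then $D(I)$ is a free $S$-module with a homogeneous basis of polynomial degrees $\exp I$.*

**Lemma 2.** *Let $\alpha\in\Phi$ and $k\ge1$, and suppose that $B\cap(\lambda+\mathbb Z\alpha)\subset\{\lambda-j\alpha:0<j<k\}$. Then for $i=0,1$, the symbol of every class in $H^i_B(\mathbb C_\lambda,\mathbb C_\lambda)_k$ lies in $D(\{\alpha\})$.*

*Proof.* Put $\mathfrak z=\ker\alpha$ and $\mathfrak s=\mathfrak I\cap\mathfrak{sl}_2^\alpha[z]$. Restrict cochains to $\mathfrak s[\xi]\oplus\mathfrak z[z,\xi]$, and multiply together the contributions of the abelian summand. This maps (2.1) to the bar complex for $\mathfrak s[\xi]$, tensored with $H^*(\mathfrak z[z,\xi],\mathfrak z)$. The map $\operatorname{res}$ factors through this one.

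Let $\sigma$ be a symbol. Modulo $\alpha$, the polynomial $\sigma(\alpha^\vee)$ is the coefficient in $\operatorname{Sym}\mathfrak z^*$ of the generator dual to $\alpha^\vee z^k\xi^{1-i}$. In rank one this generator spans its degree in $A_\infty$. So it suffices to show that, for $\mathfrak s[\xi]$, it is not in the image of $\operatorname{res}$.

Suppose it is. Represent a preimage by a roof, and take cohomology of the cone. We obtain an $\mathfrak s[\xi]$-module with weights in $\{\lambda-j\alpha:0\le j<k\}$, whose $\lambda$-weight space has a basis $u,\ (\alpha^\vee z^k\xi^{1-i})u$.

Let $x^\pm\in\mathfrak s$ be the vectors of weights $\pm\alpha$ and lowest $z$-degree, with $[x^+,x^-]=\alpha^\vee z$. Garland's identity [G] gives
$$(x^+)^k(x^-)^k\equiv\gamma\,\alpha^\vee z^k,\qquad\gamma\in\mathbb C^\times,$$
modulo the left ideal generated by $x^+\mathbb C[z]$ and the products of two elements of $\alpha^\vee z\mathbb C[z]$. Apply the odd derivation given by $\xi$ times the degree in $x^+$. This yields
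$$(x^+\xi)(x^+)^{k-1}(x^-)^k\equiv\gamma\,\alpha^\vee z^k\xi$$
modulo the analogous ideal formed with $\mathbb C[z,\xi]$. Both ideals kill $u$, and so does $(x^-)^k$. Hence $(\alpha^\vee z^k\xi^{1-i})u=0$, a contradiction. ∎

## 3. Reflection functors

### 3.1. Induction

We recall the functors of [KKM, §§2 and 4], with short proofs of the properties we need.

Let $\mathfrak p\supset\mathfrak I$ be a parahoric subalgebra, and let $\mathcal B$ be the flag variety of its Levi factor, of dimension $d$. The quotient of the supergroups of $\mathfrak p[\xi]$ and $\mathfrak I[\xi]$ is $(\mathcal B,\Omega^*)$. So restriction $\operatorname{Res}$ has a derived right adjoint $\Gamma$, given by cohomology of associated bundles, and $\Gamma$ satisfies the projection formula. In particular
$$\Gamma\mathbb C_\lambda=R\Gamma(\mathcal B,\mathcal L_\lambda\otimes\Omega^*).$$
Here $\Omega^j$ has $\xi$-degree $-j$, and $x\xi$ acts by contraction with the vector field of $x$.

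The pairing $\Gamma M\otimes\Gamma(M^*)\to\Gamma\mathbb C\to\mathbf t^{-d}\mathbb C$ is perfect: it suffices to check this for $M=\mathbb C_\lambda$, where it is Serre duality. Hence the left adjoint of $\operatorname{Res}$ is
$$\operatorname{Ind}M=(\Gamma(M^*))^*\cong\mathbf t^d\,\Gamma M.\tag{3.1}$$

Now let $\mathfrak p$ be the minimal parahoric of an affine simple root $\alpha_j$, where $0\le j\le r$. Then $\mathcal B=\mathbb P^1$. The cone of $\mathrm{Id}\to\Gamma\operatorname{Res}$ is the equivalence $\mathbf t^{-1}$, and the canonical map $\Gamma\to\mathbf t^{-1}\operatorname{Ind}$ is the isomorphism (3.1). By [AL, Theorem 5.1], these two conditions imply that $\operatorname{Res}$ is spherical. Therefore
$$\mathbf T_j=\operatorname{Cone}(\mathrm{Id}\to\operatorname{Res}\operatorname{Ind}),\qquad\mathbf T_j^{-1}=\operatorname{Fib}(\operatorname{Res}\Gamma\to\mathrm{Id})$$
are inverse autoequivalences of $\mathcal D$. They are exchanged by $M\mapsto M^*$. The projection formula gives $\mathbf T_j\operatorname{Res}\cong\mathbf t\operatorname{Res}$.

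**Lemma 3.** *Write $\alpha=\alpha_j$ and $s=s_j$. If $\langle\lambda,\alpha^\vee\rangle=0$, then $\mathbf T_j\mathbb C_\lambda\cong\mathbf t\mathbb C_\lambda$. If $\langle\lambda,\alpha^\vee\rangle>0$, then modulo the weights strictly between $\lambda$ and $s\lambda$ we have $\mathbf T_j\mathbb C_\lambda\cong\mathbb C_{s\lambda}$, and there is a triangle*
$$\mathbf t\mathbb C_\lambda\to\mathbf T_j\mathbb C_{s\lambda}\to\operatorname{Cone}(\bar\alpha:\mathbb C_{s\lambda}\to\mathbf t\mathbb C_{s\lambda}).$$
*Here $\bar\alpha\in\mathfrak h^*\subset S$ is the finite part of $\alpha$.*

*Proof.* We prove the dual statements. Let $o\in\mathbb P^1$ be the base point and $n=\langle\mu,\alpha^\vee\rangle$. Then
$$\mathbf T_j^{-1}\mathbb C_\mu=R\Gamma\big(\mathbb P^1,\mathcal L_\mu\otimes(\mathcal O(-o)\oplus\Omega^1)\big),\qquad\mathcal L_\mu\cong\mathcal O(-n).$$
For $n=0$ this is $\mathbf t^{-1}\mathbb C_\mu$. For $n<0$ only $H^0$ occurs. Its only weight outside the open segment is $s\mu$, which occurs once, in the first summand.

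For $n>0$ only $H^1$ occurs. The two summands have weights $\mu,\mu-\alpha,\dots,s\mu+\alpha$ and $\mu,\mu-\alpha,\dots,s\mu$. The $s\mu$-weight space is a quotient $\mathbf t^{-1}\mathbb C_{s\mu}$, and the two-dimensional $\mu$-weight space is a submodule.

For $x\in\mathfrak h$, the contraction $\Omega^1\to\mathcal O(-o)$ is zero if $\bar\alpha(x)=0$. Otherwise it is injective, hence surjective on $H^1$ after twisting by $\mathcal L_\mu$. So the extension class of the $\mu$-weight space is a nonzero multiple of $\bar\alpha$. ∎

### 3.2. Moving balls

Fix a $W$-invariant inner product on $P_{\mathbb R}$ that is rational on $P$. We identify a ball with the set of weights it contains.

The extended affine Weyl group $\widetilde W=W\ltimes P^\vee$ acts at level zero, with $t_\omega\lambda=\lambda-\langle\lambda,\omega\rangle\delta$. Bars denote finite parts. Put
$$\operatorname{Inv}w=\{a>0:wa<0\},\qquad n_w(v)=\#\{a\in\operatorname{Inv}w:\langle v,\bar a^\vee\rangle<0\}.$$

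**Lemma 4.** *Let $p\in P_{\mathbb R}$ and $w\in\widetilde W$ satisfy $\langle p,\bar a^\vee\rangle\notin\mathbb Z$ for all $a\in\operatorname{Inv}w$. There is an autoequivalence $\mathbf R_w$ of $\mathcal D$ such that, for every open ball $B$ centred at $p$ and every weight $\mu$ on its boundary,*
$$\mathbf R_w\mathcal D_B=\mathcal D_{\bar wB},\qquad\mathbf R_w\mathbb C_\mu\cong\mathbf t^{n_w(\mu-p)}\mathbb C_{w\mu}\ \text{ modulo }\bar wB.$$

*Proof.* The first assertion follows from the second by induction on the radius. Elements of length zero act by automorphisms of $\mathfrak I$. By composing along a reduced word, we may therefore assume $w=s_j$. Put $x=\langle p,\alpha_j^\vee\rangle$ and $n=\langle\mu,\alpha_j^\vee\rangle$.

If $0<x<1$, take $\mathbf T_j$. Use $\langle\cdot,\alpha_j^\vee\rangle$ as a coordinate on the $\alpha_j$-string through $\mu$. By Lemma 3, the weight $-n$ occurs once in $\mathbf T_j\mathbb C_\mu$, with the required shift. The other weights lie in $(-n,n-2]$ if $n>0$, and in $[n,-n)$ if $n\le0$. All of them are closer to $-x$ than $-n$ is.

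If $-1<x<0$, take $\mathbf t\mathbf T_j^{-1}$ and argue dually. In general, choose $\nu\in P$ with $0<\langle p-\nu,\alpha_j^\vee\rangle<1$ and take $\mathbb C_{s_j\nu}\otimes\mathbf T_j(\mathbb C_{-\nu}\otimes-)$. ∎

For a dominant coweight $\omega$ we have
$$\operatorname{Inv}t_\omega=\{\beta+j\delta:\beta\in\Phi^+,\ 0\le j<\langle\beta,\omega\rangle\}.\tag{3.2}$$
So if $p$ is small and strictly dominant, $\mathbf R_{t_\omega}$ is the product of the $\mathbf T_j$ and a length-zero element along a reduced word for $t_\omega$. This is the functor $\mathbf Y^\omega$ of [KKM]. Any reduced word may be used.

Let $\mu$ be a weight of $\mathbf Y^\omega\mathbb C_\lambda$. Lemma 3 gives $\mu_+\le\lambda_+$. If $\mu\in W\lambda$, then Lemma 4 gives $(\mu-\lambda,p)\ge0$ for all such $p$, so $\mu\ge\lambda$. Thus
$$\mathbf Y^\omega\mathbb C_\lambda\cong\mathbf q^{-\langle\lambda,\omega\rangle}\mathbf t^a\mathbb C_\lambda\quad\text{modulo }\{\mu\prec\lambda\},\tag{3.3}$$
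with $a$ as in Theorem C. In particular $\mathbf Y^\omega\mathcal D_B=\mathcal D_B$ for every $\prec$-lower set $B$.

We will use the *periodicity argument* of [KKM]: a graded space that is bounded below in $q$-degree, and isomorphic to a shift of itself with nonzero $q$-component, is zero.

**Lemma 5.** *Let $B$ be a finite $\prec$-lower set containing every $\mu\prec\lambda$ but not $\lambda$. Then $H_{\prec\lambda}(Z,\mathbb C_\lambda)\cong H_B(Z,\mathbb C_\lambda)$ for all $Z\in\mathcal D$.*

*Proof.* Add the missing elements of $B$ one at a time, keeping a lower set $B_1$ at each stage. Let $\mu$ be the next element, and choose $\omega$ with $\langle\lambda-\mu,\omega\rangle\ne0$. By (3.3) and periodicity, $H_{B_1}(\mathbb C_\mu,\mathbb C_\lambda)=0$. Now apply Lemma 1(c). ∎

## 4. Inflating a ball

Fix $\lambda\in P$. Call $v\in P_{\mathbb R}$ *generic* if it is orthogonal to no nonzero weight. For generic $v$, let $B(v)$ be the open ball with centre $p=\lambda-v$ and radius $|v|$. Put
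$$A(v)=H_{B(v)}(\mathbb C_\lambda,\mathbb C_\lambda),\qquad I_k(v)=\{\alpha\in\Phi:0<\langle v,\alpha^\vee\rangle\le k\}.$$
The set $I_k(v)$ is an ideal in the positive system defined by $v$. Let $\rho_v$ be the half-sum of that system. We will prove the following refinement of Theorem A.

**Theorem 6.** *The map $\operatorname{res}$ is injective on $A(v)$. The algebra $A(v)$ is free over $S$, with $r$ homogeneous generators for each $i\in\{0,1\}$ and each $q$-degree $k\ge1$. The symbols of these $r$ generators form a basis of $D(I_k(v))$.*

To deduce Theorem A, take $p$ small and strictly dominant, with $v=\lambda-p$ generic. Then $I_k(v)=I_k(\lambda)$, and $A(v)=A_\lambda$ by Lemma 5.

The balls $B(sv)$ increase with $s>0$. A point $\lambda-\beta$ with $(\beta,v)>0$ lies on the boundary when $s=|\beta|^2/2(\beta,v)$. By genericity these values are distinct for distinct $\beta$.

Call $v$ a *wall* if the boundary of $B(v)$ contains a second weight $\lambda'$. At a wall we write $B=B(v)$ and $B'=B\cup\{\lambda'\}$. For a root $\alpha$ and an integer $k\ne0$, the point $\lambda-k\alpha$ is on the boundary exactly when $\langle v,\alpha^\vee\rangle=k$. So there are two kinds of walls.

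**Non-root walls.** Here no $\langle p,\alpha^\vee\rangle$ is an integer, and no $I_k$ changes. Lemma 4 applies to every $t_\omega$, so periodicity gives
$$H_B(\mathbb C_{\lambda'},\mathbb C_\lambda)=0.\tag{4.1}$$
By Lemma 1(c), $H_B(Z,\mathbb C_\lambda)=H_{B'}(Z,\mathbb C_\lambda)$ for all $Z$.

**Root walls.** Here $\lambda'=\lambda-k\alpha$ with $k\ge1$, and $\pm\alpha$ are the only roots whose coroots are integral on $p$. Crossing the wall replaces $I=I_k(v)$ by $I'=I\setminus\{\alpha\}$ and changes no other ideal. Put $h=\operatorname{ht}\alpha=\langle\rho_v,\alpha^\vee\rangle$ and $X=\mathbb C_\lambda$.

**Lemma 7.** *At a root wall there are a shift $X'$ of $\mathbb C_{\lambda'}$, a nonzero $\ell\in\mathfrak h^*$, and autoequivalences $\mathbf T,\mathbf U$ of $\mathcal D$ preserving $\mathcal D_B$, such that the following hold modulo $B$.*

(a) *$\mathbf TX\cong X'$, and $H_B(X',X)$ lies in nonnegative $q$-degrees.*

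(b) *Put $V=\mathbf t^{-1}\mathbf T^2X$ and $K=\operatorname{Cone}(\ell:\mathbf t^{-1}X'\to X')$. There is a triangle*
$$X\xrightarrow{\ \iota\ }V\xrightarrow{\ \partial\ }K\to X[1].$$

(c) *$\mathbf UX'\cong X$ and $\mathbf UX\cong\mathbf q^k\mathbf t^{h-1}X'$.*

*Proof.* Let $a$ be the smallest positive affine root with finite part $\alpha$. Choose $w\in\widetilde W$ such that $wa=\alpha_j$ with $j\ne0$. This is possible because some coweight pairs to $1$ with $\alpha$. Since $wa$ and $w(\delta-a)$ are both positive, no inversion of $w$ has finite part $\pm\alpha$.

Apply $\mathbf R_w$ and then tensor with a character. This preserves $k$ and $h$, and reduces us to the case
$$\alpha=\alpha_j,\qquad\langle p,\alpha^\vee\rangle=0,\qquad\lambda'=s_j\lambda.$$
Now $B$ is $s_j$-stable. By Lemmas 1 and 3, (a) and (b) hold with $\mathbf T=\mathbf T_j$ and $X'=\mathbb C_{\lambda'}$. When we transport back, the map $\alpha$ becomes a nonzero endomorphism of $X'$ of degree $(0,0,1)$. By Lemma 1(b) this is some $\ell\in\mathfrak h^*$.

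For (c), let $\omega$ be the $j$-th fundamental coweight and $u=t_\omega s_j$. The element $u$ exchanges $\alpha$ and $\delta-\alpha$, and $\bar up=p$. So $\mathbf R_u$ is defined and preserves $\mathcal D_B$. Modulo $B$,
$$\mathbf R_uX\cong\mathbf q^{-\langle\lambda',\omega\rangle}\mathbf t^{n_u(v)}X',\qquad\mathbf R_uX'\cong\mathbf q^{-\langle\lambda,\omega\rangle}\mathbf t^{n_u(s_jv)}X.$$
We have $\operatorname{Inv}u=s_j(\operatorname{Inv}t_\omega\setminus\{\alpha\})$. With $\rho$ the half-sum of $\Phi^+$, formula (3.2) gives
$$n_u(v)=\langle\rho-s_j\rho_v,\omega\rangle-1,\qquad n_u(s_jv)=\langle\rho-\rho_v,\omega\rangle.$$
The difference is $h-1$, and $\langle\lambda-\lambda',\omega\rangle=k$. So a shift of $\mathbf R_u$ satisfies (c). ∎

**Lemma 8.** *The map $\operatorname{res}:\varinjlim_sA(sv)\to A_\infty$ is an isomorphism.*

*Proof.* The limit is $H_{B_\infty}(\mathbb C_\lambda,\mathbb C_\lambda)$, where $B_\infty=\{\mu:(\mu-\lambda,v)<0\}$. Let $\mathfrak a\subset\mathfrak I[\xi]$ be the sum of the weight spaces whose weights $\beta$ satisfy $(\beta,v)\le0$. Let $\nabla$ be the graded module coinduced from the $\mathfrak a$-module $\mathbb C_\lambda$.

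By the PBW theorem, $\nabla$ is an increasing union of finite-dimensional submodules $\nabla_n\supset\mathbb C_\lambda$ with $\nabla_n/\mathbb C_\lambda\in\mathcal D_{B_\infty}$. By Shapiro's lemma,
$$\varinjlim H_\emptyset(\mathbb C_\mu,\nabla_n)=H^*(\mathfrak a,\mathfrak h;\mathbb C_{\lambda-\mu}).$$
For weight reasons this is zero when $\mu\in B_\infty$. Therefore $H_{B_\infty}(-,\mathbb C_\lambda)=\varinjlim H_\emptyset(-,\nabla_n)$. When $\mu=\lambda$, only the cochains of $\mathfrak h[z,\xi]$ contribute, and the resulting isomorphism with $A_\infty$ is $\operatorname{res}$. ∎

## 5. Crossing a root wall

Fix a root wall and the data of Lemma 7. Write $H=H_B$ and $H'=H_{B'}$, and put
$$A=H(X,X),\qquad A'=H'(X,X),\qquad\tilde A=H(X',X'),\qquad F=H(X,V),$$
$$N=H(X',X),\qquad N'=H(X,X'),\qquad N''=H(X',V).$$
Composition makes $N$ and $N''$ right $\tilde A$-modules, and $N'$ and $F$ right $A$-modules.

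The functor $\mathbf U$ identifies $A$ with $\tilde A$. The functors $\mathbf U$ and $\mathbf T\mathbf U$ give isomorphisms of right modules, semilinear over graded algebra isomorphisms,
$$N\xrightarrow{\sim}N'\ \text{ of degree }(0,k,h-1),\qquad N\xrightarrow{\sim}N''\ \text{ of degree }(0,k,h).\tag{5.1}$$
The triangle of Lemma 7 gives long exact sequences
$$\cdots\to N''\xrightarrow{\partial}H(X',K)\to N[1]\to\cdots,\tag{5.2}$$
$$\cdots\to A\xrightarrow{\iota}F\xrightarrow{\partial}H(X,K)\to\cdots.\tag{5.3}$$
Since $\iota$ is invertible modulo $B'$, the map $A\to A'$ factors through $F$. By (5.1), $N'$ and $N''$ vanish in $q$-degrees $<k$. So Lemma 1(c) shows that
$$A_n\cong A'_n\ \text{ for }n<k,\qquad F_n\cong A'_n\ \text{ for }n<2k.\tag{5.4}$$

**Proposition 9.** *Suppose Theorem 6 holds for $A'$ in $q$-degrees $\le n_0$, where $n_0\ge k$. Then it holds for $A$ in these degrees. More precisely, in these degrees $A$ and $F$ embed in $A'$, and free generators can be chosen so that*
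$$A'=S[\mathcal G,y,\theta],\qquad A=S[\mathcal G,\alpha y,\alpha\theta],\qquad F=A+\theta A+yA.$$
*Here $y$ and $\theta$ have degrees $(0,k,h)$ and $(1,k,h-1)$, and $\mathcal G$ denotes the other generators.*

*Proof.*

**Step 1: $q$-degree $k$.** By (5.2), $N_0=eS\cong S/\ell$ for a class $e$ of degree $(1,0,0)$. Put $f=\mathbf Ue$. Then $N'_k=fS\cong S/\ell'$ for some nonzero linear form $\ell'$, and $H(X,K)_k$ is the cohomology of
$$S/\ell'\xrightarrow{\ \ell\ }S/\ell'.$$
If $\ell$ and $\ell'$ are proportional, it consists of two copies of $S/\ell$, generated in degrees $(0,k,h)$ and $(1,k,h-1)$. Otherwise its part with $i=0$ vanishes.

Let $i\in\{0,1\}$. By (5.3) and (5.4), the cokernel of $A^i_k\to(A')^i_k$ embeds in $H^i(X,K)_k$. By Lemma 2 and the hypothesis, taking symbols maps this cokernel onto $D(I')/D(I)$.

Passing from $I$ to $I'$ replaces one exponent $h$ by $h-1$. By [ABCHT], the Hilbert series of $D(I')/D(I)$ is therefore $t^{h-1}/(1-t)^{r-1}$. Comparing dimensions, we find that $\ell$ and $\ell'$ are proportional and that both maps from the cokernel are bijective. Since $\alpha$ kills $D(I')/D(I)$, we may take $\ell=\ell'=\alpha$.

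Thus $\partial$ is surjective in $q$-degree $k$, and $A_k$ embeds in $A'_k$. For $i=0,1$ the image consists of the classes with symbol in $D(I)$. For other $i$ it is everything.

The cokernel is cyclic for each of $i=0,1$. So one of the $r$ generators of $A'$ in that degree generates it. Call this generator $y$ for $i=0$ and $\theta$ for $i=1$. Subtract $S$-multiples of it from the other $r-1$ generators so that they lie in $A$. Put
$$c=\alpha y,\qquad\eta=\alpha\theta.$$
The symbols of the modified generators, together with that of $c$ or $\eta$, form a basis of $D(I)$. This proves the proposition in $q$-degrees $\le k$.

From now on we view $y$ and $\theta$ as elements of $F$, using (5.4). Let $j:X'\to K$ be the natural map, and normalize $\theta$ so that $\partial\theta=jf$.

**Step 2: the product $ye$.** Put $\tilde\eta=\mathbf U\eta\in\tilde A$. We claim that
$$\partial(ye)\ \text{ is a nonzero multiple of }\ j\tilde\eta.\tag{5.5}$$

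The space $H^1(K,X)_0$ embeds in $N_0$, so $\alpha$ kills it. Hence $\alpha:X\to\mathbf tX$ extends to a map
$$\phi:V\to\mathbf tX,\qquad\phi\iota=\alpha.$$
Let $X_\alpha$ be the cone of $\alpha:X\to\mathbf tX$. Complete $(\mathrm{id}_X,\phi)$ to a morphism of triangles, with third component $\psi:K\to X_\alpha$.

The class $\phi\theta\in A_k$ maps to $\alpha\theta$ in $A'$, so $\phi\theta=\eta$. Therefore the image of $\eta$ in $H(X,X_\alpha)$ is $\psi\partial\theta=(\psi j)f$.

Now apply $\mathbf U$. It carries the annihilator of $e$ in $S$ to that of $f$, so it preserves the line $\mathbb C\alpha$. Thus $\mathbf UX_\alpha\cong\mathbf q^k\mathbf t^hK$, and we obtain
$$j\tilde\eta=\mathbf U(\psi j)\circ\mathbf Uf.$$
The left side is nonzero because $\eta\notin\alpha A$. On the right, $\mathbf Uf$ lies in the degree $(1,0,0)$ part of $N$, which is spanned by $e$. The class $\mathbf U(\psi j)$ lies in the degree $(0,k,h)$ part of $H(X,K)$, which is spanned by $\partial y$. This proves (5.5).

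**Step 3: the module $N$.** Suppose the description of $A$ is known in $q$-degrees $\le n$. We claim that, in these degrees,
$$N=e\tilde A\cong\tilde A/(\alpha,\tilde\eta).\tag{5.6}$$

In this range $\tilde A$ is free, with $\alpha$ and $\tilde\eta$ among its generators. In particular $H(X',K)=j\tilde A\cong\tilde A/\alpha$.

Let $n'\le n$, and assume (5.6) in $q$-degrees $<n'$. By (5.1) and (5.5), the module $N''$ is generated by $ye$ in $q$-degrees $\le n'$. In these degrees the first map of (5.2) therefore has image $\tilde\eta(\tilde A/\alpha)$. By (5.1), $N''$ has the same graded dimension as this image, so the map is injective. Now (5.2) gives (5.6) in $q$-degree $n'$. The claim follows by induction.

Consequently, composition with $y$ maps $N_{n'}$ onto $N''_{n'+k}$ for all $n'\le n$. By (5.1) it is bijective. So the object
$$C=\operatorname{Cone}(y:\mathbf q^{-k}\mathbf t^{-h}X\to V)$$
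satisfies
$$H(X',C)=0\ \text{ in $q$-degrees }\le n+k.\tag{5.7}$$

**Step 4: $q$-degree $n$, for $k<n\le n_0$.** Assume the proposition in lower degrees. By (5.7) and Lemma 1(c), $H(X,C)_n\cong H'(X,C)_n$. Multiplication by $y$ is injective on $A'_{n-k}$, which contains $A_{n-k}$. So we have a commutative diagram with exact rows:
$$\begin{array}{ccccccccc}0&\to&A_{n-k}&\xrightarrow{y}&F_n&\to&H(X,C)_n&\to&0\\&&\downarrow&&\downarrow&&\downarrow{\scriptstyle\cong}\\0&\to&A'_{n-k}&\xrightarrow{y}&A'_n&\to&H'(X,C)_n&\to&0.\end{array}$$
It follows that
$$F_n\subset A'_n,\qquad F_n/yA_{n-k}\cong(A'/yA')_n.\tag{5.8}$$

By (5.1) and (5.6), in $q$-degrees $\le n$ the module $N'$ is generated by $f$ and killed by $\alpha$. In these degrees $H(X,K)$ is therefore an extension of two shifted copies of $N'$, and is generated over $A$ by $\partial\theta$ and $\partial y$. So $\partial$ is surjective, and (5.3) gives
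$$A_n\subset F_n=A_n+\theta A_{n-k}+yA_{n-k}.$$

Together with (5.8), this yields $A'_n=A_n+\theta A_{n-k}+yA'_{n-k}$. Since $n>k$, the last two summands are decomposable and have zero symbol. We may therefore modify the generators of $A'$ of $q$-degree $n$ so that they lie in $A$, without changing their symbols. Add them to $\mathcal G$.

Put $\mathcal A=S[\mathcal G,c,\eta]$ and $\mathcal F=\mathcal A+\theta\mathcal A+y\mathcal A$. Then $\mathcal A_n\subset A_n$, and it remains to prove equality.

The space $\mathcal F_n$ contains $yA_{n-k}$ and surjects onto $(A'/yA')_n$. So $\mathcal F_n=F_n$ by (5.8). Use $\alpha$ as one of the coordinates of $S$. Then $\mathcal A$ and $\mathcal F$ are spanned by the monomials on which
$$\deg_\alpha-\deg_y-\deg_\theta\tag{5.9}$$
is at least $0$ and at least $-1$, respectively. Hence $\mathcal F/\mathcal A$ has the graded dimension of two copies of $\mathcal A/(\alpha,\eta)$, shifted by the degrees of $\theta$ and $y$. In $q$-degree $n$, the same is true of $F/A=H(X,K)$, by (5.1) and (5.6). Thus $\mathcal A_n=A_n$. ∎

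**Proof of Theorem 6.** Fix $n_0$. For large $s$, all root walls beyond $sv$ have $k>n_0$. By (4.1), (5.4) and Lemma 8, we have $A(sv)\cong A_\infty$ in $q$-degrees $\le n_0$. This is the required statement for $sv$ in these degrees, since $I_k(sv)=\emptyset$ for $k\le n_0$.

Now decrease $s$ to $1$. Only finitely many walls are crossed. Non-root walls change nothing. Root walls with $k>n_0$ change nothing in these degrees. Proposition 9 handles the remaining walls. Since $n_0$ was arbitrary, Theorems 6 and A follow. ∎

In particular, Proposition 9, the identity (5.6) and the vanishing $H(X',C)=0$ hold in all degrees.

## 6. Proof of Theorem B

In this section $\lambda$ is dominant, with stabilizer $W_\lambda$. The functors $\Gamma$ and $\operatorname{Res}$ refer to $\mathfrak p=\mathfrak g[z]$, so $d=|\Phi^+|$. Put $Z=\operatorname{Res}L(\lambda)$. We compute
$$M_+=H_{\prec\lambda}(Z,\mathbb C_\lambda)$$
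in two ways.

### 6.1. By adjunction

We use Kostant's weight argument. The bundle $\Omega^*$ is filtered by line bundles of weights $\sum_{\beta\in\Psi}\beta$, for $\Psi\subset\Phi^+$. By the Borel–Weil–Bott theorem, each factor $L(\nu)$ of $\Gamma\mathbb C_\mu$ satisfies
$$\nu+\rho=w\mu+w\Big(\sum_{\beta\in\Psi}\beta-\rho\Big)$$
for some $w$ and $\Psi$. The last term is a weight of $L(\rho)$, so
$$\nu\le\mu_+.\tag{6.1}$$

For $\mu=\lambda$, equality holds exactly when $w\in W_\lambda$ and $\Psi=\{\beta>0:w\beta>0\}$. The corresponding factor lies in $H^{|\Psi|}(\mathcal L_\lambda\otimes\Omega^{|\Psi|})$, so these factors do not cancel. Thus, modulo the $L(\nu)$ with $\nu<\lambda$, the object $\Gamma\mathbb C_\lambda$ is an iterated extension of the objects $\mathbf t^{l(w)-d}L(\lambda)$, for $w\in W_\lambda$.

This extension splits. Indeed, the relative cochain algebra of $(\mathfrak g[z,\xi],\mathfrak g)$ is concentrated in $i=0$ in $q$-degree $0$. The bar complex then shows that $(A^{\mathfrak g}_\lambda)^1_0=0$.

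By (6.1), the adjunction between $\operatorname{Res}$ and $\Gamma$ descends to the quotient categories. Therefore:

(∗) *$M_+$ is a free right $A^{\mathfrak g}_\lambda$-module, with basis elements of degrees $(0,0,d-l(w))$ for $w\in W_\lambda$.*

### 6.2. By wall-crossing

Choose a small $\varepsilon>0$, and then a generic strictly dominant $v$ sufficiently close to $\lambda$. Put $v_\pm=(1\mp\varepsilon)v$ and $A_\pm=A(v_\pm)$. Then
$$B(v_+)=\{\mu:|\mu|<|\lambda|\},\qquad B(v_-)=\{\mu\ne\lambda:|\mu|\le|\lambda|\},$$
$$I_k(v_+)=J_{k+1}(\lambda),\qquad I_k(v_-)=J_k(\lambda).$$
By Lemma 5, $M_+=H_{B(v_+)}(Z,\mathbb C_\lambda)$. Also $H_{B(v_-)}(Z,\mathbb C_\lambda)=A_-$, because $Z\cong\mathbb C_\lambda$ modulo $B(v_-)$.

Between $v_+$ and $v_-$ there is one root wall for each $\alpha\in\Phi^+\setminus J_1(\lambda)$. At such a wall the centre $p$ is small and $\langle p,\alpha^\vee\rangle=0$. So in the proof of Lemma 7 we may take $w\in W$, and no character twist is needed. The functor $\mathbf R_w$ is then a product of functors $\mathbf T_j$ and $\mathbf t\mathbf T_j^{-1}$ with $j\ne0$. Consequently $\mathbf TZ\cong\mathbf tZ$.

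**Lemma 10.** *At such a wall put $M=H_B(Z,X)$ and $M'=H_{B'}(Z,X)$. Suppose $M'$ is free over $(A')^0$. Then $M$ embeds in $\alpha M'$, is free over $A^0$, and satisfies $(A')^0\otimes_{A^0}\alpha^{-1}M\cong M'$.*

*Proof.* Put $G=H_B(Z,V)$. Since $H_B(X',C)=0$, we have $H_B(Z,C)=H_{B'}(Z,C)$.

Suppose inductively that $M_{n-k}$ embeds in $M'$. The diagram of Step 4, with $Z$ as first argument, shows that $G_n$ embeds in $M'_n$ and that $(G/yM)_n\cong(M'/yM')_n$.

The composite $G_n\xrightarrow{\phi}M_n\to M'_n$ is multiplication by $\alpha$, so $\phi$ is injective on $G_n$. Since $\mathbf TZ\cong\mathbf tZ$, we have
$$G=H_B(Z,\mathbf t^{-1}\mathbf T^2X)\cong H_B(Z,\mathbf tX)$$
as graded spaces. So $\phi$ is bijective by a dimension count. Hence $M_n$ embeds in $M'_n$, with image $\alpha G_n$. This completes the induction.

Now $G=\alpha^{-1}M$ is an $A$-submodule of $M'$, and $yM=cG$. Thus $G/cG\cong M'/yM'$, which is free over $A^0/c\cong(A')^0/y$. Multiplication by $c$ is injective on $G$. By the graded Nakayama lemma, a lift of a homogeneous basis of $G/cG$ is both an $A^0$-basis of $G$ and an $(A')^0$-basis of $M'$. ∎

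Let $\Pi\in S$ be the product of the roots in $\Phi^+\setminus J_1(\lambda)$. Apply (4.1) and Lemma 10 successively, starting from $v_-$. We obtain an $A_+$-submodule
$$\mathcal M=\Pi^{-1}M_+\subset A_-,$$
free over $A_+^0$, such that
$$A_-^0\otimes_{A_+^0}\mathcal M\cong A_-.\tag{6.2}$$
In particular $\mathcal M_0=S$, and $\mathcal M\supset A_+^0$.

### 6.3. Comparison

The right action of $A^{\mathfrak g}_\lambda$ on $\mathcal M$ is multiplication through the algebra homomorphism $A^{\mathfrak g}_\lambda\to A_-$ induced by $\operatorname{Res}$. By (∗), this homomorphism is injective, and $\mathcal M$ has an $A^{\mathfrak g}_\lambda$-basis contained in $S$.

The image of $(A^{\mathfrak g}_\lambda)_0$ lies in $S^{W_\lambda}$, because the $\lambda$-weight space of a $\mathfrak g[z,\xi]$-module is equivariant for the stabilizer of $\lambda$ in the normalizer of the torus. By (∗) the two have the same Hilbert series, so they are equal. Hence
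$$\mathcal M=S\otimes_{S^{W_\lambda}}A^{\mathfrak g}_\lambda,$$
and $\mathcal M$ is a subalgebra of $A_-$.

By (6.2), the quotient of $\mathcal M$ by the augmentation ideal of $A_+^0$ is the exterior algebra on the odd generators of $A_-$. Since $\mathcal M$ is a free $A_+^0$-module, it is a free algebra. Its even generators are those of $A_+$, and its odd generators have the degrees of those of $A_-$.

Finally, $A^{\mathfrak g}_\lambda$ is a direct summand of $\mathcal M$ as an $S^{W_\lambda}$-module, so it is a free module. Moreover
$$A^{\mathfrak g}_\lambda\otimes_{S^{W_\lambda}}\mathbb C=\mathcal M\otimes_S\mathbb C.$$
So $A^{\mathfrak g}_\lambda$ is a free algebra over $S^{W_\lambda}$. For each $k\ge1$ its generators have degrees $(0,k,m+1)$ with $m\in\exp J_{k+1}(\lambda)$, and $(1,k,m)$ with $m\in\exp J_k(\lambda)$. The ring $S^{W_\lambda}$ is polynomial, on generators of degrees $(0,0,m+1)$ with $m\in\exp J_1(\lambda)$. This proves Theorem B. ∎

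## 7. Proof of Theorem C

Suppose a family of objects of $\mathcal D/\mathcal D_B$ has no morphisms of degree $i<0$ between its members. Then every bounded complex of finite sums of their $(\mathbf q,\mathbf t)$-shifts has a total object. The construction is exact and compatible with DG functors. It comes from the maps $H^0\xleftarrow{\sim}\tau_{\le0}\operatorname{RHom}\to\operatorname{RHom}$.

Fix $\lambda$. Suppose the algebra $H_B(X,X)$ of an object $X$ is as in Theorem 6. Let $\operatorname{Kos}(X)$ be the total object of the Koszul complex that starts with $X$ in degree $0$ and is built from the even generators
$$X\to\mathbf q^k\mathbf t^{m+1}X,\qquad1\le k\le n_\lambda.$$
These elements minimally generate the ideal of $H^0_B(X,X)$ generated by everything in $q$-degrees $1,\dots,n_\lambda$. So $\operatorname{Kos}(X)$ is independent of choices up to isomorphism, and is preserved by equivalences.

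Call an object of $\mathcal D/\mathcal D_B$ *liftable* if it is isomorphic to the image of an object of
$$\mathcal D_B^\perp=\{M\in\mathcal D:H_\emptyset(\mathcal D_B,M)=0\}.$$
The quotient functor is fully faithful on $\mathcal D_B^\perp$, and idempotents split in $\mathcal D$. So liftable objects are closed under cones and direct summands, and their lifts are unique up to isomorphism.

Let $v=\lambda-p$ be generic, with $p$ small and strictly dominant.

**Lemma 11.** *The object $\operatorname{Kos}(\mathbb C_\lambda)$ of $\mathcal D/\mathcal D_{B(sv)}$ is liftable for $0<s\le1$.*

*Proof.* For small $s$ the ball is empty and there is nothing to prove. At a non-root wall, the same lift still works by (4.1).

Consider a root wall. It has $k\le n_\lambda$. Assume that $\operatorname{Kos}(X)$ is liftable modulo $B$. Then so is $\operatorname{Kos}(V)\cong\mathbf t^{-1}\mathbf T^2\operatorname{Kos}(X)$.

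By (5.1) and (5.6), the spaces $N$ and $N''$ lie in degrees $i\ge1$. Hence so do $H(K,X)$ and $H(K,V)$. It follows that there are no morphisms of negative degree among $X$ and $V$, and that $H^0(V,V)$ embeds in $F^0\subset(A')^0$.

The image of $H^0(V,V)$ multiplies $F^0$ into itself. By (5.9) it lies in $A^0$, and by dimension it equals $A^0$. So $A^0$ acts on both $X$ and $V$. The map $y$ commutes with these actions, as can be checked in $A'$.

Let $E$ be the total object of the Koszul complex tensored with $[\mathbf q^{-k}\mathbf t^{-h}X\xrightarrow{y}V]$. It has three properties.

* It is the cone of a map from a shift of $\operatorname{Kos}(X)$ to $\operatorname{Kos}(V)$, so it is liftable modulo $B$.
* It is an iterated extension of shifts of $C$, so $H_B(X',E)=0$. Its lift therefore lies in $\mathcal D_{B'}^\perp$.
* Modulo $B'$, it is a shift of the Koszul complex on the even generators of $A'$ of $q$-degrees $1,\dots,n_\lambda$, together with the redundant element $c=\alpha y$.

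By the third property, a shift of $\operatorname{Kos}(X)$, formed modulo $B'$, is a direct summand of $E$. Hence it is liftable. ∎

Define $\mathbb M_\lambda\in\mathcal D_{B(v)}^\perp$ to be the lift of $\operatorname{Kos}(\mathbb C_\lambda)$.

**Support.** By Lemma 5, we can also form $\operatorname{Kos}(\mathbb C_\lambda)$ in $\mathcal D/\mathcal D_{\prec\lambda}$, and there it is right orthogonal to $\mathcal D_{B(v)}$. So is $\mathbb M_\lambda$. These two objects are isomorphic modulo $B(v)$, hence already in $\mathcal D/\mathcal D_{\prec\lambda}$. Thus $\mathbb M_\lambda\in\mathcal D_{\preceq\lambda}$, and the coefficient of the weight $\lambda$ in its supercharacter is the product in (1).

**Parts (2) and (3).** The functor $\mathbf Y^\omega$ preserves $\mathcal D_{B(v)}$ by Lemma 4, and therefore also its orthogonal. By (3.3) it sends $\mathbb C_\lambda$, and hence $\operatorname{Kos}(\mathbb C_\lambda)$, to the stated shift. Uniqueness of lifts gives (2). The objects $\mathbb M_\lambda$ are finite-dimensional, so (3) follows from (2), Lemma 1(a) and periodicity.

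**Part (1).** We claim that
$$H_\emptyset(\mathbb M_\lambda,\mathbb C_\mu)=H_\emptyset(\mathbb C_\mu,\mathbb M_\lambda)=0\quad\text{unless }\mu\succeq\lambda.\tag{7.1}$$
Let $\mu\not\succeq\lambda$. By induction, the vanishing holds for all weights below $\mu$. Then (3.3), part (2) and periodicity give it for $\mu$.

So the character of $\mathbb M_\lambda$ is supported on $\{\mu\preceq\lambda\}$ and is orthogonal to all lower monomials. It is therefore a multiple of $E_\lambda$, with the leading coefficient found above.

**Part (4).** Let $\lambda$ and $\mu$ be dominant. By (3.1) and (6.1), the complex $\operatorname{Ind}\mathbb M_\lambda$ involves only the $L(\nu)$ with $\nu\le\lambda$. By §6.1, the coefficient of $L(\lambda)$ in its character is nonzero. By adjunction and (7.1), it is orthogonal to $L(\nu)$ for $\nu<\lambda$. So its character is a nonzero multiple of $P_\lambda$.

By adjunction, the graded Ext space from $\operatorname{Ind}\mathbb M_\lambda$ to $\operatorname{Ind}\mathbb M_\mu$ is
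$$H_\emptyset(\mathbb M_\lambda,\operatorname{Res}\operatorname{Ind}\mathbb M_\mu).$$
By (7.1) this vanishes unless $\lambda\le\mu$. By (3.1) it is also a shift of $H_\emptyset(\operatorname{Res}\operatorname{Ind}\mathbb M_\lambda,\mathbb M_\mu)$, which vanishes unless $\mu\le\lambda$. So it is zero whenever $\lambda\ne\mu$. ∎
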